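\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\zo}{\{0,1\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\sens}{\mathrm{sens}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\bU}{\boldsymbol{U}}

\begin{document}

\title{Average versus maximum sensitivity:\\ the monotone setting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Servedio and Tan that the average sensitivity of a monotone boolean function is asymptotically smaller than its maximum sensitivity. We show that maximum sensitivity $k$ forces average sensitivity $O(k/\sqrt{\log k})$. To our knowledge, no $o(k)$ bound was previously known. The proof grows a decision tree from the top down and tracks its impurity. In the other direction, we construct monotone functions with maximum sensitivity at most $k$ and average sensitivity $\tilde{\Omega}(k^{2/3})$, improving on the $k^{0.61}$ example of O'Donnell and Servedio.
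\end{abstract}

\section{Introduction}

The aim of this paper is to understand how far apart two basic measures of a boolean function $f:\zo^n\to\zo$ must be. Call a coordinate $i$ {\sl sensitive at $x$} if flipping $x_i$ changes $f(x)$. The two measures are:
\begin{enumerate}
\item the {\sl maximum sensitivity} $\sens(f)$, the largest number of sensitive coordinates at any input;
\item the {\sl average sensitivity}, or {\sl total influence}, $\Inf(f)$, the expected number of sensitive coordinates at a uniform random input.
\end{enumerate}
Upper bounds on total influence yield Fourier concentration, junta approximations, and learning algorithms. The most immediate such bound is $\Inf(f)\le\sens(f)$. For general functions it cannot be improved, since both sides equal $k$ for the parity of $k$ variables.

\paragraph{Monotonicity and the conjecture of Servedio and Tan.}
Can a monotone function behave like parity, with a typical input being sensitive in a constant fraction as many coordinates as the worst one? In 2010, Servedio and Tan conjectured that it cannot:
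\[ \Inf(f)=o(\sens(f))\qquad\text{for monotone $f$, as $\sens(f)\to\infty$.} \]
The conjecture is recorded in the open problem collections~\cite{OD12,FHH14}.

For monotone functions, sensitivity equals certificate complexity~\cite{Nis91}. The conjecture is therefore about monotone functions that have both a DNF and a CNF of width $k$. Either representation alone gives $\Inf(f)=O(k)$~\cite{Bop97,Ama11}. Neither alone gives more, as the Tribes function and its dual show. A proof has to use the two together.

\paragraph{\cite{OS07}.}
The closest earlier work is that of O'Donnell and Servedio. They proved that a monotone function computed by a depth-$d$ decision tree has total influence at most $\sqrt d$. A DNF and a CNF of width $k$ can be combined into a tree of depth $k^2$ (see~\cite{BdW02}), so this route leads back to exactly the trivial bound $\Inf(f)\le k$. They also gave the strongest example of which we are aware, a monotone function with $\Inf(f)\approx\sens(f)^{0.61}$.

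\paragraph{Our contributions.}
\begin{enumerate}
\item We prove the Servedio--Tan conjecture.
\item We deduce it from an inequality that holds for {\sl all} boolean functions and {\sl all} product distributions on $\zo^n$, and that only needs certificates to be short in mean square.
\item We raise the exponent of the best example from $0.61$ to $2/3$.
\end{enumerate}

\begin{theorem}[Our main result]\label{thm:main}
Let $k\ge2$, and let $f:\zo^n\to\zo$ be monotone with $\sens(f)\le k$. Then
\[ \Inf(f)\le \frac{46\,k}{\sqrt{\log k}}. \]
\end{theorem}

This settles the conjecture. It does not determine the extremal growth rate, which our results place between $\tilde\Omega(k^{2/3})$ and $O(k/\sqrt{\log k})$.

\subsection{Formal statements of our results}

\begin{definition}[Certificates]
A set $W\subseteq[n]$ is a {\sl certificate for $f$ at $x$} if $f(y)=f(x)$ for every $y$ that agrees with $x$ on $W$. A {\sl certificate assignment} chooses a certificate $W(x)$ for each $x$. For $b\in\zo$, we write $C_b(f)$ for the least integer such that every $x\in f^{-1}(b)$ has a certificate of at most that size.
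\end{definition}

\begin{definition}[Total correlation]
Let $\mathcal D$ be the product distribution on $\zo^n$ with $\Pr[\bx_i=1]=p_i\in(0,1)$. Put $\sigma_i=\sqrt{p_i(1-p_i)}$ and $\chi_i(x)=(x_i-p_i)/\sigma_i$. The {\sl total correlation} of $f$ is
\[ L_{\mathcal D}(f):=\sum_{i=1}^n\big|\E_{\mathcal D}[f\chi_i]\big|. \]
\end{definition}

\paragraph{Our main inequality.} Theorem~\ref{thm:main} is a special case of the following.

\begin{theorem}[Short certificates force small total correlation]\label{thm:general}
Let $f:\zo^n\to\zo$ be any function, $W$ a certificate assignment for $f$, and $\mathcal D$ a product distribution. Suppose $k_0,k_1\ge2$ satisfy
\[ \E_{\bx\sim\mathcal D}\big[\,|W(\bx)|^2\cdot\Ind[f(\bx)=b]\,\big]\le k_b^2\qquad\text{for $b\in\zo$.} \]
Then
\[ L_{\mathcal D}(f)\le 23\sqrt{\frac{k_0k_1}{\log\min\{k_0,k_1\}}}. \]
\end{theorem}

The minimum cannot be replaced by a maximum. The OR of $n$ bits with $p_i=1/n$ has total correlation $\Theta(\sqrt n)$, and it satisfies the hypothesis with $k_0=n$ and $k_1=2$.

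\paragraph{A lower bound.} Our second result limits how much Theorem~\ref{thm:main} can be improved.

\begin{theorem}[Our lower bound]\label{thm:lower}
For every sufficiently large $k$ there is a monotone function $f$ with $\sens(f)\le k$ and $\Inf(f)=\Omega(k^{2/3}/\log^2k)$.
\end{theorem}

\subsection{Related work}

Our starting point is the analysis of top-down decision tree heuristics by Blanc, Lange, and Tan~\cite{BLT20}. They fix one small decision tree and apply the OSSS inequality~\cite{OSSS05,JZ11} to its restriction at every leaf of the tree being grown. This supplies influential variables. Monotonicity turns influence into correlation, and splitting on a variable lowers the impurity by an amount proportional to its squared correlation. Since the impurity is bounded, this can only continue for so long.

We follow the same plan, with a fixed certificate assignment in place of the fixed tree. We use the bounded impurity to limit the total influence, where they use it to limit the size of the tree. The main new step is to split first on the variables whose correlation is {\sl small} compared to how often they occur in certificates.

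\paragraph{Other ideas that we use.}
That opposite certificates must conflict is classical (see~\cite{BdW02}). Benjamini, Schramm, and Wilson~\cite{BSW05} applied this to two independent inputs, and Lemma~\ref{lem:conflict} is their argument. Querying variables that occur often in certificates, and charging the queries to the certificates' remaining size, comes from work on the conjectures of Rudich and Tardos~\cite{KSS11,Smy02}. Following the variance and the degree-one coefficients as the input is gradually revealed is central to the work of Eldan and Gross~\cite{EG22}. Gaining a logarithm by collecting variance from many scales is reminiscent of Newman and Piza's bound for first-passage percolation~\cite{NP95}. Our lower bound uses a critical branching process, as does the monotone construction of~\cite{BSW05}.

\subsection{Preliminaries}

Logarithms are base $2$, and random inputs, leaves, and sets are set in {\bf boldface}. A function is {\sl monotone} if, after negating some of its variables, it is non-decreasing in every coordinate. Such negations do not affect $\sens$, $\Inf$, or $C_b$. We write $\mathcal U$ for the uniform distribution. We need two standard facts.

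\begin{fact}[Influence and correlation]\label{fact:inf}
If $f$ is monotone then $\Inf(f)=2L_{\mathcal U}(f)$.
\end{fact}

\begin{fact}[\cite{Nis91}]\label{fact:nisan}
If $f$ is monotone then $\sens(f)=\max\{C_0(f),C_1(f)\}$.
\end{fact}

Given these, Theorem~\ref{thm:main} follows from Theorem~\ref{thm:general} with $\mathcal D=\mathcal U$ and $k_0=k_1=k$.

\section{Certificates and total correlation: Theorem~\ref{thm:general}}

Fix $f$, $W$, and $\mathcal D$ as in Theorem~\ref{thm:general}, and let $\bx\sim\mathcal D$. Fix signs $s_i\in\{\pm1\}$ with $s_i\E[f\chi_i]=|\E[f\chi_i]|$. Neither $W$ nor the signs will change during the proof.

We identify a leaf $\ell$ of a decision tree with the subcube of inputs that reach it, and write $\free(\ell)$ for the set of coordinates that it leaves unfixed. The {\sl impurity} of $\ell$ is
\[ V(\ell):=\Var[f\mid\ell]=\Pr[f=0\mid\ell]\cdot\Pr[f=1\mid\ell], \]
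which is the Gini criterion up to a factor of $4$.

\begin{definition}[Correlation and frequency]
For $i\in\free(\ell)$ and $b\in\zo$, let
\[ a_i^b(\ell):=\Pr[\,f(\bx)=b\text{ and }i\in W(\bx)\mid\ell\,]. \]
The {\sl correlation} and the {\sl frequency} of $i$ at $\ell$ are
\[ c_i(\ell):=s_i\,\E[f\chi_i\mid\ell]\qquad\text{and}\qquad h_i(\ell):=\sqrt{a_i^0(\ell)\,a_i^1(\ell)}. \]
Their totals are $L(\ell):=\sum_{i\in\free(\ell)}c_i(\ell)$ and $H(\ell):=\sum_{i\in\free(\ell)}h_i(\ell)$.
\end{definition}

At the root, $L$ equals $L_{\mathcal D}(f)$. The next lemma plays the part that the OSSS inequality plays in~\cite{BLT20}.

\begin{lemma}[Impurity forces frequency]\label{lem:conflict}
For every leaf $\ell$, we have $V(\ell)\le\sum_{i\in\free(\ell)}h_i(\ell)^2$.
\end{lemma}

\begin{proof}
Draw $\bx$ and $\by$ independently from $\mathcal D$ conditioned on $\ell$. The event that $f(\bx)=0$ and $f(\by)=1$ has probability $V(\ell)$. On this event some $i\in W(\bx)\cap W(\by)$ has $\bx_i\ne\by_i$, since otherwise a single input would agree with both certificates. Such an $i$ is free, because both inputs lie in $\ell$. A union bound gives $V(\ell)\le\sum_{i\in\free(\ell)}a_i^0(\ell)a_i^1(\ell)$.
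\end{proof}

\begin{remark}[Context for Lemma~\ref{lem:conflict}]
The OSSS inequality produces variables of large influence. Lemma~\ref{lem:conflict} only produces variables of large frequency, and these may have almost no influence. The general relation between correlation and frequency, stated next, runs in the opposite direction to the one we would like. Our procedure will enforce a partial converse.
\end{remark}

\begin{proposition}[Correlation is at most frequency]\label{prop:ch}
For every leaf $\ell$ and $i\in\free(\ell)$, we have $|c_i(\ell)|\le h_i(\ell)$. In particular, $L(\ell)\le H(\ell)$.
\end{proposition}

\begin{proof}
Conditioned on $\ell$, let $u^+$ and $u^-$ be the probabilities that changing $x_i$ from $0$ to $1$ increases and decreases $f$, respectively. These events do not depend on $\bx_i$, and $|c_i(\ell)|=\sigma_i|u^+-u^-|$. A coordinate that is sensitive at $x$ lies in every certificate at $x$, so
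\[ a_i^1(\ell)\ge p_iu^++(1-p_i)u^-\qquad\text{and}\qquad a_i^0(\ell)\ge(1-p_i)u^++p_iu^-. \]
Hence $h_i(\ell)\ge\sigma_i\max\{u^+,u^-\}\ge|c_i(\ell)|$.
\end{proof}

\begin{proposition}[The effect of splitting]\label{prop:split}
Fix a leaf $\ell$ and a set $R\subseteq\free(\ell)$. Let $\bl'$ be the leaf obtained by querying all coordinates in $R$, on an input drawn from $\mathcal D$ conditioned on $\ell$. Then:
\begin{enumerate}
\item $\E[L(\bl')]=L(\ell)-\sum_{i\in R}c_i(\ell)$;
\item $\E[H(\bl')]\le H(\ell)-\sum_{i\in R}h_i(\ell)$;
\item $\E[V(\bl')]\le V(\ell)-\sum_{i\in R}c_i(\ell)^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $i\in\free(\ell)\setminus R$. Both $c_i$ and $a_i^b$ are conditional expectations of fixed functions of the input. Therefore $\E[c_i(\bl')]=c_i(\ell)$ and $\E[a_i^b(\bl')]=a_i^b(\ell)$, and Cauchy--Schwarz gives $\E[h_i(\bl')]\le h_i(\ell)$. Summing over these $i$ proves the first two claims.

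For the third, let $g=\E[f\mid\bl']$, a function of the coordinates in $R$. By the law of total variance, $V(\ell)-\E[V(\bl')]=\Var[g\mid\ell]$. Conditioned on $\ell$, the functions $(\chi_i)_{i\in R}$ are orthonormal with mean zero, and $\E[g\chi_i\mid\ell]=s_ic_i(\ell)$. The claim is now Bessel's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

We grow a randomized decision tree in rounds. In each round, the procedure of Figure~\ref{fig:round} is applied at every leaf, with a common parameter $\alpha\in(0,1]$.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.9\linewidth}
\vspace{4pt}
$\textsc{Round}_\alpha(\ell)$:
\begin{enumerate}
\item (Clean) While some $i\in\free(\ell)$ has $c_i(\ell)<\alpha\,h_i(\ell)$, query the least such $i$ and replace $\ell$ by the resulting leaf.
\item (Halve) Toss an independent fair coin for each coordinate. Query every free coordinate whose coin shows heads.
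\end{enumerate}
\vspace{1pt}
\end{minipage}}
\caption{One round, described along the path followed by the input.}
\label{fig:round}
\end{figure}

Here is the idea, for $k_0=k_1=k$. Cleaning is cheap: it removes at most $\alpha$ units of correlation per unit of frequency. After cleaning, Lemma~\ref{lem:conflict} becomes a statement about correlations, so halving removes an $\Omega(\alpha^2)$ fraction of the impurity. A certificate of size $k$ survives about $\log k$ halvings. If $\alpha$ is a large enough multiple of $1/\sqrt{\log k}$, the impurity is nearly gone before the certificates are, and nearly pure leaves carry little correlation. The next two lemmas make this precise.

\begin{lemma}[Useful properties of a round]\label{lem:round}
Let $\bl'$ be the leaf reached by $\textsc{Round}_\alpha(\ell)$ on an input drawn from $\mathcal D$ conditioned on $\ell$. Then:
\begin{enumerate}
\item $\E[L(\bl')-\alpha H(\bl')]\ge\frac12\big(L(\ell)-\alpha H(\ell)\big)$;
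\item $\E[V(\bl')]\le(1-\alpha^2/2)\,V(\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:split}, a cleaning query to $i$ raises the conditional expectation of $L-\alpha H$ by at least $\alpha h_i-c_i>0$, and does not raise that of $V$. There are at most $n$ such queries. It therefore suffices to prove both claims for the halving step, started at a leaf $\ell$ where $c_i(\ell)\ge\alpha h_i(\ell)\ge0$ for all free $i$.

Apply Proposition~\ref{prop:split} and average over the coins. This gives $\E[L(\bl')]=L(\ell)/2$ and $\E[H(\bl')]\le H(\ell)/2$, which proves the first claim. It also gives
\[ V(\ell)-\E[V(\bl')]\ \ge\ \frac12\sum_{i\in\free(\ell)}c_i(\ell)^2\ \ge\ \frac{\alpha^2}{2}\sum_{i\in\free(\ell)}h_i(\ell)^2\ \ge\ \frac{\alpha^2}{2}\,V(\ell), \]
where the last step is Lemma~\ref{lem:conflict}.
\end{proof}

Now run a sequence of rounds from the root, with parameters fixed in advance. Let $\bl_t$ be the leaf that $\bx$ reaches after $t$ rounds, and define
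\[ L_t:=2^t\,\E[L(\bl_t)],\qquad H_t:=2^t\,\E[H(\bl_t)],\qquad V_t:=\E[V(\bl_t)]. \]
The expectations are over both $\bx$ and the coins. Write $K:=\sqrt{k_0k_1}$ and $k:=\min\{k_0,k_1\}$.

\begin{lemma}[Nearly pure leaves have small total frequency]\label{lem:pure}
If $t\le\log k$, then $H_t\le\sqrt2\,K\,V_t^{1/4}$.
\end{lemma}

\begin{proof}
For a leaf $\ell$ and $b\in\zo$, let
\[ S_b(\ell):=\E\big[\,|W(\bx)\cap\free(\ell)|^2\cdot\Ind[f(\bx)=b]\ \big|\ \ell\,\big]. \]
By Cauchy--Schwarz,
\[ \sum_{i\in\free(\ell)}a_i^b(\ell)=\E\big[\,|W(\bx)\cap\free(\ell)|\cdot\Ind[f(\bx)=b]\ \big|\ \ell\,\big]\le\sqrt{\Pr[f=b\mid\ell]\cdot S_b(\ell)}. \]
A second application gives $H(\ell)^2\le(\sum_ia_i^0(\ell))(\sum_ia_i^1(\ell))$, and so
\begin{equation}\label{eq:H}
H(\ell)\le\big(V(\ell)\,S_0(\ell)\,S_1(\ell)\big)^{1/4}.
\end{equation}

Toss all coins in advance, independently of $\bx$. Let $\bU$ be the set of coordinates whose first $t$ coins all show tails. Whatever the cleaning steps do, $\free(\bl_t)\subseteq\bU$. For fixed coins the procedure is a deterministic decision tree. Hence, given the coins and $\bl_t$, the input is distributed as $\mathcal D$ conditioned on $\bl_t$. Given $\bx$, the size of $W(\bx)\cap\bU$ is $\mathrm{Bin}(|W(\bx)|,2^{-t})$. Therefore
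\begin{align*}
\E[S_b(\bl_t)]&\le\E\big[\,|W(\bx)\cap\bU|^2\cdot\Ind[f(\bx)=b]\,\big]\\
&\le\E\big[\,(4^{-t}|W(\bx)|^2+2^{-t}|W(\bx)|)\cdot\Ind[f(\bx)=b]\,\big]\\
&\le4^{-t}k_b^2+2^{-t}k_b \tag*{(Cauchy--Schwarz)}\\
&\le2\cdot4^{-t}k_b^2. \tag*{($2^t\le k_b$)}
\end{align*}
Take expectations in~\eqref{eq:H} and apply H\"older's inequality:
\[ \E[H(\bl_t)]\le\big(V_t\cdot4\cdot16^{-t}k_0^2k_1^2\big)^{1/4}=2^{-t}\cdot\sqrt2\,K\,V_t^{1/4}.\qedhere \]
\end{proof}

It remains to choose the parameters. Let $J\ge0$ be the largest integer with $16(4^J-1)\le\log k$. By maximality $16\cdot4^{J+1}>\log k$, so
\begin{equation}\label{eq:J}
2^{-J}<8/\sqrt{\log k}.
\end{equation}
For $0\le j\le J$ put $\alpha_j:=2^{j-J}$. We run phases $j=0,\dots,J-1$, where phase $j$ consists of $12/\alpha_j^2$ rounds with parameter $\alpha_j$. Let $t_j$ be the number of rounds in the first $j$ phases. Then $t_0=0$ and $t_J=16(4^J-1)\le\log k$, so Lemma~\ref{lem:pure} applies throughout.

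By the second claim of Lemma~\ref{lem:round}, each phase multiplies the expected impurity by at most $e^{-6}<2^{-8}$. Thus $V_{t_j}\le2^{-8j}$, and Lemma~\ref{lem:pure} gives
\begin{equation}\label{eq:Hj}
H_{t_j}\le\sqrt2\,K\,4^{-j}\qquad\text{for }0\le j\le J.
\end{equation}
By the first claim of Lemma~\ref{lem:round}, the quantity $L_t-\alpha_jH_t$ does not decrease during phase $j$. Since $H_{t_{j+1}}\ge0$,
\[ L_{t_j}-L_{t_{j+1}}\le\alpha_jH_{t_j}\qquad\text{for }0\le j<J. \]
At the end, Proposition~\ref{prop:ch} gives $L_{t_J}\le H_{t_J}=\alpha_JH_{t_J}$. Adding these inequalities and using~\eqref{eq:Hj} and~\eqref{eq:J},
\[ L_{\mathcal D}(f)=L_0\le\sum_{j=0}^J\alpha_jH_{t_j}\le\sqrt2\,K\,2^{-J}\sum_{j=0}^J2^{-j}\le\frac{16\sqrt2\,K}{\sqrt{\log k}}. \]
As $16\sqr2<23$, Theorem~\ref{thm:general} follows.\qed

\section{An improved lower bound: Theorem~\ref{thm:lower}}

The survival of a critical branching process is a monotone event with large total influence, and its certificates are small on typical inputs. Maximum sensitivity is a worst-case measure, so we must also handle atypical inputs. We do so by accepting whenever the process is unusually crowded.

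\paragraph{The basic function.}
Let $m$ be a large even integer and $\Lambda:=3\log m$. Take $m$ disjoint complete binary trees of depth $m$, with one variable per edge, for a total of $n\le m2^{m+1}$ variables. An edge is {\sl open} if its variable is $1$ and {\sl closed} otherwise. A vertex is {\sl reached} if the path from its root to it is open.

For $g,r\ge0$ with $g+r\le m$, let $N_{g,r}$ be the number of vertices at depth $g$ that have a reached descendant at depth $g+r$. A vertex counts as its own descendant, so $Z_g:=N_{g,0}$ is the number of reached vertices at depth $g$. Call an input {\sl crowded} if
\[ N_{g,r}\ge B_r:=\Big\lceil\frac{\Lambda m}{r+1}\Big\rceil\qquad\text{for some $g$ and $r$.} \]
Define $\varphi(x):=1$ if $Z_m\ge1$ or $x$ is crowded, and $\varphi(x):=0$ otherwise. This is a non-decreasing function of the set of reached vertices, and hence of $x$.

\begin{proposition}[Upper bounds on certificate size]\label{prop:cert}
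$C_0(\varphi)=O(m^2\log m)$ and $C_1(\varphi)=O(m\log^2m)$.
\end{proposition}

\begin{proof}
If $\varphi(x)=0$ then $Z_g\le\Lambda m$ for all $g$. So at most $2\Lambda m^2$ closed edges lead down from reached vertices. Any input in which these edges are closed reaches only vertices that $x$ reaches. They therefore form a certificate.

Every $1$-input lies above a minimal $1$-input, whose open edges certify it. So let $x$ be a minimal $1$-input. If $Z_m\ge1$ then $x$ is a single path of length $m$. Otherwise $N_{g,r}\ge B_r$ for some pair, and $d:=g+r\ge1$ because $N_{0,0}=m<B_0$. By minimality, the open edges of $x$ are a union of paths from roots to depth $d$.

Close the last edge of one such path. This removes exactly one reached vertex, so it lowers each $N_{g',r'}$ by at most one. The resulting input is not crowded, again by minimality. Hence $x$ satisfies $N_{g',r'}\le B_{r'}$ for all $g'$ and $r'$, and its number of open edges is
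\[ \sum_{g'=1}^dN_{g',\,d-g'}\le\sum_{r'=0}^{m-1}B_{r'}=O(m\log^2m).\qedhere \]
\end{proof}

\begin{lemma}[Lower bound on typical sensitivity]\label{lem:sens}
With probability $\Omega(1)$, a uniform random input to $\varphi$ has at least $m/2$ sensitive coordinates.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower} assuming Lemma~\ref{lem:sens}]
We equalize the two certificate sizes by composing the dual of $\varphi$ with a nearly balanced version of $\varphi$.

Let $q:=\Pr[\varphi=1]$. By~\eqref{eq:pi} below, $q\ge1-(1-\frac3{m+3})^m\ge\frac12$. Let $\tau:\zo^{2m}\to\zo$ accept the $\lceil4^m/(2q)\rceil$ lexicographically largest strings, and put $\psi(x,y):=\varphi(x)\wedge\tau(y)$. Both $\tau$ and $\psi$ are non-decreasing, and
\[ q':=\Pr[\psi=1]\in[\tfrac12,\tfrac12+4^{-m}]. \]
Since $\Pr[\tau=1]\ge\frac12$, we have $\Inf(\psi)\ge\Inf(\varphi)/2=\Omega(m)$. Also $C_b(\psi)\le C_b(\varphi)+2m$ for both $b$.

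Let $\varphi^\dagger(x):=1-\varphi(1-x_1,\dots,1-x_n)$, and define the non-decreasing function
\[ f(z^1,\dots,z^n):=\varphi^\dagger\big(\psi(z^1),\dots,\psi(z^n)\big) \]
on disjoint blocks of variables. For a non-decreasing function, a minimal certificate for the value $b$ contains only coordinates equal to $b$. Since $C_b(\varphi^\dagger)=C_{1-b}(\varphi)$, Proposition~\ref{prop:cert} yields
\[ C_b(f)\le C_{1-b}(\varphi)\cdot C_b(\psi)=O(m^3\log^3m)\qquad\text{for $b\in\zo$.} \]

A coordinate of block $j$ is sensitive for $f$ exactly when it is sensitive for $\psi$ at $z^j$ and $j$ is sensitive for $\varphi^\dagger$. The second event depends only on the other blocks. So $\Inf(f)$ equals $\Inf(\psi)$ times the expected number of sensitive coordinates of $\varphi^\dagger$ under independent bits of mean $q'$. That distribution is within total variation distance $n4^{-m}=o(1)$ of uniform. By Lemma~\ref{lem:sens}, $\Inf(f)=\Omega(m^2)$.

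Finally, choose $m=\Theta(k^{1/3}/\log k)$ with a small enough constant. Then $\sens(f)\le k$ by Fact~\ref{fact:nisan}, and $\Inf(f)=\Omega(k^{2/3}/\log^2k)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sens}}

Suppose $x$ is not crowded and $N_{m/2,\,m/2}=1$. Then $\varphi(x)=1$, and all open paths from a root to depth $m$ share their first $m/2$ edges. Closing any one of these edges makes $Z_m=0$ and keeps the input uncrowded, so each of them is sensitive. It suffices to show that $\Pr[N_{m/2,\,m/2}=1]=\Omega(1)$ and $\Pr[\text{crowded}]=o(1)$.

Let $\pi_r$ be the probability that a given vertex at depth at most $m-r$ begins an open downward path of length $r$. Then $\pi_0=1$ and $\pi_{r+1}=1-(1-\pi_r/2)^2$. So $1/\pi_{r+1}-1/\pi_r=1/(4-\pi_r)\in[\frac14,\frac13]$, which gives
\begin{equation}\label{eq:pi}
\frac3{r+3}\le\pi_r\le\frac4{r+4}.
\end{equation}
Given $Z_g$, the count $N_{g,r}$ is $\mathrm{Bin}(Z_g,\pi_r)$. Each reached internal vertex has $\mathrm{Bin}(2,\frac12)$ reached children, so $(Z_g)$ is a martingale with mean $m$ and $\Var[Z_g]=mg/2$.

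By Chebyshev's inequality, $Z:=Z_{m/2}$ lies in $[m/4,7m/4]$ with probability at least $5/9$. For such $Z$ and $m\ge12$,~\eqref{eq:pi} gives $Z\pi_{m/2}\ge1$ and $(1-\pi_{m/2})^Z\ge(1+8/m)^{-7m/4}\ge e^{-14}$. Therefore
\[ \Pr[N_{m/2,\,m/2}=1]=\E\big[Z\pi_{m/2}(1-\pi_{m/2})^{Z-1}\big]\ge\tfrac59e^{-14}. \]

By Doob's maximal inequality, $\max_gZ_g>\Lambda m/24$ with probability at most $24/\Lambda$. Now fix $g$ and $r$, and condition on any value $Z_g\le\Lambda m/24$. By~\eqref{eq:pi} the mean of $N_{g,r}$ is at most $B_r/6$, so the Chernoff bound shows that $N_{g,r}\ge B_r$ with probability at most $2^{-B_r}$. For large $m$, every $B_r$ is at least $2.5\log m$. Hence
\[ \Pr[\text{crowded}]\le\frac{24}\Lambda+(m+1)^2m^{-2.5}=o(1), \]
as required.\qed

\section{Revisiting known bounds on total influence}

Boppana's theorem~\cite{Bop97} gives $\Inf(f)=O(\log S)$ for a DNF or CNF of size $S$. Tribes shows that this is tight for monotone DNFs. Parity shows that it is tight for functions with both a small DNF and a small CNF. It is no longer tight when the two assumptions are combined.

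\begin{corollary}[Small DNF and CNF]
Let $S\ge4$. If a monotone function $f$ has a DNF with at most $S$ terms and a CNF with at most $S$ clauses, then
\[ \Inf(f)=O\big(\log S/\sqrt{\log\log S}\big). \]
Consequently, for every fixed $\varepsilon>0$, it is $\varepsilon$-close under $\mathcal U$ to a function of $S^{o(1)}$ variables.
\end{corollary}

\begin{proof}
Let $W(x)$ be the variables of a term that $x$ satisfies or of a clause that $x$ falsifies. A union bound gives $\Pr[|W(\bx)|\ge w]\le2S\cdot2^{-w}$, so $\E[|W(\bx)|^2]=O(\log^2S)$. Apply Theorem~\ref{thm:general} and Fact~\ref{fact:inf}. The last claim follows from Friedgut's theorem~\cite{Fri98}, that every boolean $f$ is $\varepsilon$-close to a function of $2^{O(\Inf(f)/\varepsilon)}$ variables.
\end{proof}

Next, every boolean function satisfies $\Inf(f)\le\deg(f)$, where $\deg$ denotes the degree as a real multilinear polynomial.

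\begin{corollary}[Low degree]
If $f$ is monotone and $\deg(f)\le d$, where $d\ge2$, then $\Inf(f)\le46\,d/\sqrt{\log d}$.
\end{corollary}

\begin{proof}
Assume $f$ is non-decreasing. Fixing the zeros of a minimal $1$-input restricts $f$ to the AND of the remaining variables, so $C_1(f)\le d$. Symmetrically $C_0(f)\le d$. Apply Fact~\ref{fact:nisan} and Theorem~\ref{thm:main}.
\end{proof}

Finally, since Theorem~\ref{thm:general} holds at every bias, it limits how sharp a threshold can be.

\begin{corollary}[Thresholds]
Let $f$ be non-decreasing with $\sens(f)\le k$, where $k\ge2$. Let $F(p)$ be its acceptance probability on independent bits of mean $p\in(0,1)$. Then
\[ F'(p)\le\frac{23\,k}{\sqrt{p(1-p)\log k}}. \]
\end{corollary}

\begin{proof}
Let $\mathcal D$ be this distribution. By the Margulis--Russo formula, $F'(p)$ is the expected number of sensitive coordinates under $\mathcal D$, which equals $L_{\mathcal D}(f)/\sqrt{p(1-p)}$. Apply Fact~\ref{fact:nisan} and Theorem~\ref{thm:general}.
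\end{proof}

\section{Conclusion}

A monotone function of maximum sensitivity $k$ has average sensitivity $o(k)$, as Servedio and Tan conjectured. The proof carries the impurity argument for top-down decision tree induction over to a setting where only short certificates are given. We leave three questions open.

\begin{enumerate}
\item {\sl A polynomial gap.} Is $\Inf(f)=O(\sens(f)^{1-c})$ for all monotone $f$ and some constant $c>0$? By Theorem~\ref{thm:lower}, any such $c$ is at most $1/3$. Our argument loses its force once $\alpha\ll1/\sqrt{\log k}$, since $\log k$ rounds are then guaranteed to remove only a small fraction of the impurity.
\item {\sl Non-monotone examples.} Theorem~\ref{thm:general} allows arbitrary functions and asks only for a mean-square bound on certificate size. Is the factor $\sqrt{\log k}$ optimal in that generality?
\item {\sl Beyond certificates.} Is $L_{\mathcal U}(f)=o(\sens(f))$ for every boolean function? Without monotonicity, certificates can be much larger than the sensitivity, and one would need a substitute for Lemma~\ref{lem:conflict}.
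\end{enumerate}

\end{document}
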